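\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{url,paralist}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\Sym{\mathfrak{S}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{{\huge Regular simplices in arbitrary metrics}\\
{\huge and the topological Borsuk problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every metric inducing the usual topology on $\R^3$ has
four equidistant points, and that every such metric on $\R^4$ has five. Hence
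the topological Borsuk number of $\R^3$ is~$4$ and that of $\R^4$ is at
least~$5$, which answers Soibelman's question from 1977 in these dimensions.
The proof computes a Hopf invariant in two ways: the symmetries of a pentagon
force it to be non-zero, while the fact that a distance depends on only two
points forces it to vanish. We also prove that the topological Borsuk number of
$\R^n$ is $O(n^2\log n)$. For large $n$ it is therefore smaller than the
Euclidean Borsuk number, which answers Soibelman's second question in the
negative.
\end{abstract}

\section{Introduction}

The topological Borsuk problem asks how much of Borsuk's partition problem is
decided by the topology of~$\R^n$ alone. For a metric $d$ on $\R^n$ let
$B(\R^n,d)$ be the least $q$ such that every compact set with more than one
point is a union of $q$ closed sets of smaller diameter. The \emph{topological
Borsuk number} $B(\R^n)$ is the minimum of $B(\R^n,d)$ over all metrics that
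induce the usual topology. Soibelman introduced this invariant around 1977,
proved that $B(\R^2)=3$, and asked two questions \cite{S80,S02}. Is
$B(\R^n)\ge n+1$? Is the minimum attained by the Euclidean metric?

A set of $n+1$ equidistant points cannot be split into $n$ parts of smaller
diameter. For metrics that come from a norm, such sets were found with the help
of convexity by Petty \cite{Petty} for $n=3$, by Makeev \cite{Mak} for $n=4$,
and recently by Yang and, independently, Chalmers for $n=5$ (see \cite{Yang}).
For arbitrary metrics, Blagojevi\'c and Ziegler \cite{BZ} found on every
$2$-sphere a tetrahedron whose edges fall into two classes of equal length, and
Angel and Borja \cite{AB} found equilateral $p$-gons for primes $p$. To our
knowledge, no lower bound better than $B(\R^n)\ge3$ has been known in any
dimension. The main result of this paper is the following.

\begin{theorem}\label{Th:Simplex}
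Let $n\in\{3,4\}$ and let $d$ be a metric on $\R^n$ that induces the usual
topology. Then there are $n+1$ distinct points $\xi_0,\dots,\xi_n\in\R^n$ such
that all the distances $d(\xi_i,\xi_j)$, $i\neq j$, are equal.
\end{theorem}

For the Euclidean metric on $\R^3$ four parts always suffice \cite{Egg}, and a
metric on $\R^n$, $n\ge 4$, can be restricted to $\R^4$. So we obtain:

\begin{corollary}\label{Cor:Borsuk}
$B(\R^3)=4$, and $B(\R^n)\ge5$ for all $n\ge4$.
\end{corollary}

The Euclidean Borsuk number is at least $1.2^{\sqrt n}$ for large $n$, by the
theorem of Kahn and Kalai \cite{KK}. Our second result shows that this growth
is not topological, so that the answer to Soibelman's second question is no.

\begin{theorem}\label{Th:Upper}
$B(\R^n)\le 320\,n^2\ln n$ for all $n\ge2$.
\end{theorem}

\begin{remark}
The proof of Theorem \ref{Th:Simplex} does not need the triangle inequality. It
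applies to every continuous symmetric function $d\ge0$ that vanishes exactly on
the diagonal. In particular, the image of any injective continuous map from a
$3$-ball (a $4$-ball) to a metric space contains four (five) equidistant points.
\end{remark}

\begin{remark}
The inequality $B(\R^n)\ge n+1$ remains open for $n\ge5$ (see Section
\ref{Sec:Open}). Our proof uses five points even for $n=3$. The natural
four-point test map scheme cannot produce a regular tetrahedron in any
dimension (Section \ref{Sec:Four}).
\end{remark}

\section{Setting up the equivariant problem}\label{Sec:Setup}

In this section and the next, $n\in\{3,4\}$ and $d$ is as in Theorem
\ref{Th:Simplex}. Five points will be labelled by the residues modulo $5$. The
symmetric group $\Sym_5$ acts on all spaces below by relabelling. We use the
subgroup $\Z_5$ generated by $i\mapsto i+1$ and the permutation
$\sigma:i\mapsto 2i$, which normalizes it.

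\subsubsection*{The configuration space.}

Let
\[
\Omega:=(\R^n)^5\setminus\{(x,x,x,x,x)\mid x\in\R^n\}.
\]
This is the complement of a linear subspace of codimension $4n$. It deformation
retracts equivariantly to the unit sphere $S^{4n-1}$ of the subspace
$x_0+\dots+x_4=0$, on which $\Z_5$ acts freely.

\subsubsection*{The target space.}

An \emph{edge} is a set of two labels, and the coordinates of $\R^{10}$ are
indexed by the ten edges. Given $t\in\R^{10}$, call the edge $e$ \emph{long} if
$t_e$ is a largest coordinate of $t$, and \emph{short} otherwise. Let
\[
T:=\{t\in\R^{10}\mid\text{every set of $n+1$ labels contains a short edge}\}.
\]
This set is open and $\Sym_5$-invariant. For $n=4$ it consists of the
non-constant vectors. For $n=3$ it consists of the vectors for which no label
belongs to all short edges.

\subsubsection*{The test map.}

Define a continuous $\Sym_5$-equivariant map by
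\[
\tau:\Omega\to\R^{10},\qquad \tau(x_0,\dots,x_4)_{\{i,j\}}:=d(x_i,x_j).
\]

\begin{proposition}\label{Prop:Test}
If $\tau(\Omega)\not\subseteq T$, then there are $n+1$ distinct equidistant
points in $(\R^n,d)$.
\end{proposition}

\begin{proof}
Let $\tau(x)\notin T$. Then there are $n+1$ labels such that any two of the
corresponding points have distance $\max_{i,j}d(x_i,x_j)$. This number is
positive because $x\in\Omega$.
\end{proof}

\subsubsection*{The Hopf form.}

The group $\Z_5$ has fixed points in $T$, so it gives no obstruction by itself.
We use a secondary invariant, the functional cup product of Steenrod
\cite{Ste}. All cochains are singular cochains.

Let $f:Y\to X$ be a continuous map, where $Y\simeq S^{4n-1}$ and
$H^{4n-1}(X;\Q)=H^{4n}(X;\Q)=0$. The last condition holds for $X=T$, since $T$
is open in $\R^{10}$ and $4n-1\ge11$. For rational $2n$-cocycles $a,b$ on $X$
choose cochains $\alpha$ on $Y$ and $c$ on $X$ with $\delta\alpha=f^*a$ and
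$\delta c=a\cup b$, and set
\begin{equation}\label{eq:Hopf}
h_f(a,b):=[\alpha\cup f^*b-f^*c]\in H^{4n-1}(Y;\Q)\cong\Q .
\end{equation}
The cochains $\alpha$ and $c$ are unique up to coboundaries, so their choice
does not matter. If $a$ is replaced by $a+\delta a'$, then $\alpha+f^*a'$ and
$c+a'\cup b$ give the same cocycle. If $b$ is replaced by $b+\delta b'$, then
$\alpha$ and $c+a\cup b'$ change the cocycle by $-\delta(\alpha\cup f^*b')$.
Thus $h_f$ is a bilinear form on $H^{2n}(X;\Q)$, which we call the \emph{Hopf
form} of $f$. It is natural in $X$ and in $Y$. In particular, whether it
vanishes is not affected by composing $f$ with homotopy equivalences. For $n=4$
we have $T\simeq S^8$, and the Hopf form of a map $\Omega\to T$ is the classical
Hopf invariant of a map $S^{15}\to S^8$.

\begin{theorem}\label{Th:Hopf}
Let $n\in\{3,4\}$.
\begin{compactenum}[\rm(A)]
\item Every $\Sym_5$-equivariant map $f:\Omega\to T$ has non-zero Hopf form.
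\item If $\tau(\Omega)\subseteq T$, then the Hopf form of $\tau:\Omega\to T$ is
zero.
\end{compactenum}
\end{theorem}

Together, (A) and (B) show that $\tau(\Omega)\not\subseteq T$. Theorem
\ref{Th:Simplex} then follows from Proposition \ref{Prop:Test}.

\section{Proof of Theorem \protect\ref{Th:Hopf}}

For part (A) we split a $\Z_5$-equivariant Euler class into two summands and
apply $\sigma$ to one of them (Section \ref{Sec:Euler}). This gives two classes
with disjoint supports in $T$ whose pull-backs are linked in a lens space
(Section \ref{Sec:A}). The action of $\Z_p$ on the edges of a $p$-gon was
already used in \cite{AB}. The splitting is an elementary counterpart of the
fact, known from the Sullivan conjecture \cite{Lan}, that homotopy fixed points
of a $p$-group distinguish the components of the fixed point set. For part (B)
we find generators of $H^{2n}(T;\Q)$ with small supports (Section
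\ref{Sec:Gen}), and unlink their pull-backs by looking at only three of the five
points (Section \ref{Sec:B}).

\subsection{Splitting an Euler class}\label{Sec:Euler}

The edges form two $\Z_5$-orbits, the \emph{sides} and the \emph{diagonals} of a
pentagon. For $t\in\R^{10}$ write
\[
s_i:=t_{\{i,i+1\}},\qquad g_i:=t_{\{i-1,i+1\}},\qquad
\mu(t):=\max_i s_i-\max_i g_i .
\]
The permutation $\sigma$ exchanges sides and diagonals, so
\begin{equation}\label{eq:mu}
\mu(\sigma t)=-\mu(t).
\end{equation}

\begin{lemma}\label{Lem:F}
There are a sum $V$ of $n$ non-trivial one-dimensional complex representations
of $\Z_5$ and a continuous $\Z_5$-equivariant map $F:T\to V$ such that
$F(t)=0$ implies $\mu(t)\ne0$.
\end{lemma}

\begin{proof}
Let $\zeta:=\exp(2\pi\sqrt{-1}/5)$ and $r_i:=\max_jg_j-g_i\ge0$. Define
\[
F(t):=\begin{cases}
\big(\sum_i\zeta^is_i,\ \sum_i\zeta^{2i}s_i,\ \sum_i\zeta^ig_i,\
\sum_i\zeta^{2i}g_i\big), & n=4,\\[1mm]
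\big(\sum_i\zeta^is_i,\ \sum_i\zeta^{2i}s_i,\ \sum_i\zeta^ir_ir_{i+1}\big),
& n=3.
\end{cases}
\]
The generator of $\Z_5$ multiplies each coordinate of $F$ by a fixed primitive
fifth root of unity. This defines $V$. Suppose that $t\in T$ satisfies $F(t)=0$
and $\mu(t)=0$. Since the $s_i$ are real, all four non-trivial Fourier
coefficients of $(s_i)$ vanish, so the $s_i$ are equal. As $\mu(t)=0$, all sides
are long, and the diagonal $\{i-1,i+1\}$ is long exactly if $r_i=0$.

For $n=4$ the $g_i$ are equal as well. Then all edges are long, which
contradicts $t\in T$.

For $n=3$ choose $k$ with $r_k=0$. In the last coordinate of $F(t)$ only the
terms with $i=k+1,k+2,k+3$ can be non-zero. The numbers
$\zeta^{k+1},\zeta^{k+2},\zeta^{k+3}$ lie in an open half-plane bounded by a
line through $0$, and their coefficients are non-negative. Hence $r_ir_{i+1}=0$
for all $i$. So the set $\{i\mid r_i>0\}$ has no two consecutive elements, and it
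is contained in $\{j-1,j+1\}$ for some $j$. The only edges that can be short are
then $\{j-2,j\}$ and $\{j,j+2\}$. Both contain $j$, which contradicts $t\in T$.
\end{proof}

Let $\mathrm E:=\mathrm E\Sym_5$. For a $\Z_5$-space $X$ we denote the Borel
construction by $\widehat X:=\mathrm E\times_{\Z_5}X$, and similarly for maps.
Recall that $H^*(\mathrm B\Z_5;\Z)=\Z[U]/5U$ with $\deg U=2$. Since $\Omega$ is
$(4n-2)$-connected, the projection $\widehat\Omega\to\mathrm B\Z_5$ induces an
isomorphism
\begin{equation}\label{eq:iso}
\Z/5\cong H^{2n}(\mathrm B\Z_5;\Z)\longrightarrow H^{2n}(\widehat\Omega;\Z).
\end{equation}

\begin{lemma}\label{Lem:ab}
For every $\Sym_5$-equivariant map $f:\Omega\to T$ there are classes
$a,b\in H^{2n}(\widehat T;\Z)$ with
\[
a\cup b=0,\qquad \widehat f^{\,*}a\ne0,\qquad \widehat f^{\,*}b\ne0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{Lem:F}, the sign of $\mu$ splits $C:=F^{-1}(0)$ into two disjoint
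$\Z_5$-invariant sets $C_+$ and $C_-$, both closed in $T$. Let
$W_\pm\subseteq\widehat T$ be the Borel construction of $T\setminus C_\pm$.
These two open sets cover $\widehat T$.

The map $F$ is a section of the complex vector bundle over $\widehat T$
associated with $V$, and it has no zero on $W_+\cap W_-$. So the Euler class of
this bundle, which is the pull-back of the top Chern class
$c_n(V)\in H^{2n}(\mathrm B\Z_5;\Z)$, comes from the group
\[
H^{2n}(\widehat T,W_+\cap W_-;\Z)\cong
H^{2n}(\widehat T,W_+;\Z)\oplus H^{2n}(\widehat T,W_-;\Z).
\]
Here the isomorphism is given by the relative Mayer--Vietoris sequence. Thus the
Euler class is a sum $a_++a_-$, where $a_\pm$ restricts to zero on $W_\pm$.

The class $c_n(V)$ is a product of $n$ non-zero multiples of $U$, so it is not
zero. By (\ref{eq:iso}) we get
$\widehat f^{\,*}a_++\widehat f^{\,*}a_-\neq0$. Choose a sign $\epsilon$ with
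$\widehat f^{\,*}a_\epsilon\ne0$ and put $a:=a_\epsilon$.

Since $\sigma$ normalizes $\Z_5$, its diagonal action on $\mathrm E\times\Omega$
and $\mathrm E\times T$ descends to homeomorphisms of $\widehat\Omega$ and
$\widehat T$ that commute with $\widehat f$. So $b:=\sigma^*a$ satisfies
$\widehat f^{\,*}b=\sigma^*\widehat f^{\,*}a\ne0$. By (\ref{eq:mu}) the sets
$C_\epsilon$ and $\sigma^{-1}C_\epsilon$ are disjoint, so the open sets
$W_\epsilon$ and $\sigma^{-1}W_\epsilon$ cover $\widehat T$. The class $a$
vanishes on the first of them and $b$ on the second. Therefore $a\cup b=0$.
\end{proof}

\subsection{The Hopf form of an equivariant map}\label{Sec:A}

The space $\widehat\Omega$ is homotopy equivalent to the lens space
$S^{4n-1}/\Z_5$. Hence $H^{4n-1}(\widehat\Omega;\Z)\cong\Z$ and
$H^j(\widehat\Omega;\F_5)\cong\F_5$ for $0\le j\le 4n-1$. By Poincar\'e duality,
the product of non-zero classes in $H^{2n-1}(\widehat\Omega;\F_5)$ and
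$H^{2n}(\widehat\Omega;\F_5)$ is non-zero; see \cite[Example 3.41]{Hat}.

Represent the classes from Lemma \ref{Lem:ab} by integral cocycles, again called
$a$ and $b$. By that lemma and (\ref{eq:iso}), there are integral cochains $c$
on $\widehat T$ and $\gamma$ on $\widehat\Omega$ with
\[
\delta c=a\cup b,\qquad \delta\gamma=5\,\widehat f^{\,*}a .
\]
Then
\[
z:=\gamma\cup\widehat f^{\,*}b-5\,\widehat f^{\,*}c
\]
is an integral cocycle of degree $4n-1$. Modulo $5$, the cochain $\gamma$ is a
cocycle whose integral Bockstein is $[\widehat f^{\,*}a]\ne0$. So its class in
$H^{2n-1}(\widehat\Omega;\F_5)$ is not zero. The non-zero class
$[\widehat f^{\,*}b]$ is not divisible by $5$, by (\ref{eq:iso}), so its
reduction modulo $5$ is not zero either. The reduction of $[z]$ is the product of
these two classes. Consequently $[z]\ne0$ in
$H^{4n-1}(\widehat\Omega;\Z)\cong\Z$, and hence also with rational coefficients.

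Now pull all cochains back along the five-fold coverings
$\mathrm E\times\Omega\to\widehat\Omega$ and $\mathrm E\times T\to\widehat T$.
A finite covering is injective in rational cohomology, so the pull-back of
\[
\tfrac15z=\tfrac15\gamma\cup\widehat f^{\,*}b-\widehat f^{\,*}c
\]
is not a coboundary. It is a cocycle of the form (\ref{eq:Hopf}) for the map
$\mathrm{id}\times f:\mathrm E\times\Omega\to\mathrm E\times T$. Since
$\mathrm E$ is contractible, $h_f\ne0$. This proves part (A).

\subsection{Generators of $H^{2n}(T;\Q)$}\label{Sec:Gen}

In the rest of this section coefficients are rational. We use
Poincar\'e--Lefschetz duality \cite[Section VI.8]{Bre} in the following form:
for compact polyhedra $L\subseteq K$ in $S^m$ there is an isomorphism
\begin{equation}\label{eq:dual}
H_p(K,L)\cong H^{m-p}(S^m\setminus L,\,S^m\setminus K),
\end{equation}
natural with respect to inclusions.

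Let $I$ range over the sets of $6-n$ labels, that is, over triples for $n=3$ and
over pairs for $n=4$. Put
\[
C_I:=\{t\in\R^{10}\mid\text{the short edges of $t$ are exactly the edges
contained in $I$}\}.
\]
These are pairwise disjoint subsets of $T$.

\begin{lemma}\label{Lem:Gen}
The sets $C_I$ are closed in $T$, and $H^{2n}(T)$ is spanned by classes
$\beta_I$ such that
\begin{compactenum}[\rm(i)]
\item $\beta_I$ restricts to zero on $T\setminus C_I$, and
\item each $\beta_I$ is a linear combination of the $\beta_J$ with $J\ne I$.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $\Delta$ be the $9$-simplex that has one vertex for each of the ten edges. A
non-constant $t\in\R^{10}$ can be written uniquely as $t_e=m-\lambda y_e$ with
$m\in\R$, $\lambda>0$ and $y\in\partial\Delta\cong S^8$. The short edges are
those with $y_e>0$. This gives a homeomorphism
\[
T\cong\R\times(0,\infty)\times(\partial\Delta\setminus A).
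\]
Here $A=\emptyset$ for $n=4$, while for $n=3$ we have $A=A_0\cup\dots\cup A_4$,
where $A_i$ is the tetrahedron spanned by the four edges that contain $i$.

Let $D_I$ be the face of $\Delta$ spanned by the edges contained in $I$. It has
dimension $8-2n$ and meets $A$ exactly in its boundary. The set $C_I$
corresponds to $D_I\setminus A$, so it is closed in $T$. Let $\beta_I$ be the
image of $[D_I]$ under the isomorphisms
\[
H_{8-2n}(\partial\Delta,A)\cong H^{2n}(\partial\Delta\setminus A)\cong H^{2n}(T).
\]
The class $[D_I]$ vanishes in $H_{8-2n}(\partial\Delta,A\cup D_I)$, so (i)
follows from the naturality of (\ref{eq:dual}).

For $n=4$ every vertex $D_I$ generates $H_0(\partial\Delta)$, and we are done.
For $n=3$ the boundary map $H_2(\partial\Delta,A)\to H_1(A)$ is an isomorphism.
Two tetrahedra $A_i$ and $A_j$ meet only in the vertex $\{i,j\}$. Deform each
$A_i$, keeping its vertices fixed, onto the four segments that join its
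barycenter to its vertices. This retracts $A$ to a subdivided complete graph on
the five labels, and takes $\partial D_I$ to the $3$-cycle with vertex set~$I$.
The $3$-cycles span the first homology of a complete graph. Each of them is a
signed sum of the three other $3$-cycles in a set of four vertices that
contains it.
\end{proof}

\subsection{The Hopf form of the test map}\label{Sec:B}

Assume that $\tau(\Omega)\subseteq T$. The next lemma is the only place where we
use that each coordinate of $\tau$ depends on just two of the five points.

\begin{lemma}\label{Lem:Unlink}
If $I\neq J$, then $h_\tau(\beta_I,\beta_J)=0$.
\end{lemma}

\begin{proof}
Choose an edge $e\subseteq I$ with $e\not\subseteq J$, and a triple of labels
$P\supset e$ with $P\not\subseteq I$. Then:
\begin{equation}\label{eq:cases}
\text{on $C_I$ the edge $e$ is short and another edge in $P$ is long;}\qquad
\text{on $C_J$ the edge $e$ is long.}
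\end{equation}

We first choose a sphere in $\Omega$ that is adapted to $P$. The subspace
$\{x\in(\R^n)^5\mid\sum_{i\in P}x_i=0\}$ is a linear complement of the diagonal.
Write its points as $(y,w)\in\R^{2n}\times\R^{2n}$, where $y=(x_i)_{i\in P}$ is
a triangle with barycenter $0$ and $w$ consists of the other two points. Both
factors carry the Euclidean norm inherited from $(\R^n)^5$. If $y=0$ and
$\|w\|=1$, then the edges in $P$ have length $0$ and some other edge has
positive length, so all edges in $P$ are short. By compactness there is an
$\varepsilon>0$ such that all edges in $P$ are short whenever
$\|y\|\le\varepsilon$ and $\|w\|=1$. Let
\[
\Sigma:=\partial\big(\{\|y\|\le\varepsilon\}\times\{\|w\|\le1\}\big)
\cong S^{4n-1}.
\]
The inclusion $\Sigma\subset\Omega$ is a homotopy equivalence, so we may replace
$\tau$ by its restriction to $\Sigma$. By (\ref{eq:cases}) and the choice of
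$\varepsilon$, the compact sets $Z_I:=\Sigma\cap\tau^{-1}(C_I)$ and
$Z_J:=\Sigma\cap\tau^{-1}(C_J)$ are contained in $S\times D$, where
\[
S:=\{\|y\|=\varepsilon\}\cong S^{2n-1},\qquad D:=\{\|w\|\le1\}.
\]

Next we separate $Z_I$ from $Z_J$. Let $O\subseteq S$ be the open set of
triangles $y$ in which $e$ has smaller $d$-length than some other edge of the
triangle. The sphere $S$ is invariant under the permutations of $P$, so
$O\ne S$. By (\ref{eq:cases}), the projection $S\times D\to S$ maps $Z_I$ into
$O$ and $Z_J$ into $S\setminus O$. A sufficiently fine triangulation of $S$ has a
subcomplex $Q\subseteq O$ that contains the projection of $Z_I$. The set
$N:=Q\times D\subset\Sigma$ contains $Z_I$ and is disjoint from $Z_J$. Since $Q$
is a proper subcomplex of a $(2n-1)$-sphere, (\ref{eq:dual}) gives
\begin{equation}\label{eq:zero}
H^{2n}(\Sigma,\Sigma\setminus N)\cong H_{2n-1}(N)\cong H_{2n-1}(Q)=0 .
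\end{equation}

Finally we evaluate (\ref{eq:Hopf}). We say that a cochain vanishes on a set if
it vanishes on all singular simplices in that set. The cochains that vanish on
each member of an open cover form an acyclic complex
\cite[Proposition 2.21]{Hat}. By Lemma \ref{Lem:Gen}(i), we can represent
$\beta_I$ by a cocycle $a$ that vanishes on $T\setminus C_I$, and $\beta_J$ by a
cocycle $b$ that vanishes on $T\setminus C_J$. These two open sets cover $T$,
and $a\cup b$ vanishes on both. So $a\cup b=\delta c$ for a cochain $c$ that
vanishes on both. The cocycle $\tau^*a$ vanishes on $\Sigma\setminus N$. By
(\ref{eq:zero}) it equals $\delta\alpha$ for a cochain $\alpha$ that vanishes on
$\Sigma\setminus N$. Now the cocycle $\alpha\cup\tau^*b-\tau^*c$ vanishes on
$\Sigma\setminus N$ and on $\Sigma\setminus Z_J$. These open sets cover
$\Sigma$, so the cocycle is a coboundary.
\end{proof}

By Lemma \ref{Lem:Gen}(ii) and bilinearity, $h_\tau(\beta_I,\beta_I)=0$ as well.
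The classes $\beta_I$ span $H^{2n}(T)$, so $h_\tau=0$. This proves part (B), and
with it Theorems \ref{Th:Hopf} and \ref{Th:Simplex}.

\section{Proof of Theorem \protect\ref{Th:Upper}}

We construct a metric from bump functions with rationally independent
logarithmic weights (Section \ref{Sec:Metric}). In this metric the diameters of
every compact set are controlled by a directed graph with out-degrees at most
one (Section \ref{Sec:Graph}), and a random covering completes the proof
(Section \ref{Sec:Cover}). The use of genericity to make distance graphs sparse
is in the spirit of the work on typical norms in \cite{ABS}. The covering is a
geometric version of Linial's colouring by cover-free families \cite{Lin}.

\subsection{The metric}\label{Sec:Metric}

Let $n\ge2$. In this section $|\cdot|$ and $\dist$ refer to the maximum norm,
and
\[
\ell:=4n+1,\qquad M:=12\,\ell\,(n+1).
\]
For $s\in\{2^k\mid k\in\Z\}$, a \emph{tile of scale $s$} is an open cube
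\[
v=s\big(z+\tfrac{i}{n+1}(1,\dots,1)+(0,1)^n\big),\qquad z\in\Z^n,\quad
0\le i\le n .
\]
Every point lies in at most $n+1$ tiles of each scale. To a tile $v$ of scale
$s$ we attach the function
\[
\varphi_v(x):=\min\big\{1,\ \tfrac{2n+2}{s}\dist(x,\R^n\setminus v)\big\}.
\]
Each of the $n$ coordinates of a point $x$ is closer than $s/(2n+2)$ to the set
$s(\Z+\frac i{n+1})$ for at most one value of $i$. There are $n+1$ values, so at
every scale there is a tile $v$ with $\varphi_v(x)=1$.

Two tiles $v,w$ of the same scale $s$ are \emph{remote} if
$\dist(v,w)\ge\ell s$. For each of the countably many unordered remote pairs
choose a weight $a_{vw}=a_{wv}\in[s,2s]$, in such a way that the numbers
$\ln a_{vw}$ are linearly independent over $\Q$. Define
\begin{equation}\label{eq:rho}
\rho(x,y):=\sup\{a_{vw}\,\varphi_v(x)\,\varphi_w(y)\mid v,w\text{ remote}\}.
\end{equation}

\begin{lemma}\label{Lem:Metric}
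The supremum in {\rm(\ref{eq:rho})} is attained, and
\begin{equation}\label{eq:compare}
\frac{|x-y|}{3\ell}\le\rho(x,y)\le\frac{2|x-y|}{\ell}.
\end{equation}
The function $d:=\rho^{1/M}$ is a metric that induces the usual topology on
$\R^n$.
\end{lemma}

\begin{proof}
A term of scale $s$ is at most $2s$, and it vanishes unless $|x-y|\ge\ell s$.
This gives the upper bound. For $x\ne y$ let $s$ be the largest scale with
$(\ell+2)s\le|x-y|$. Tiles $v,w$ of this scale with
$\varphi_v(x)=\varphi_w(y)=1$ are remote. Hence
$\rho(x,y)\ge s>|x-y|/(2\ell+4)$, which gives the lower bound. Only finitely
many terms exceed a given positive number, so the supremum is attained.

The function $\rho$ is symmetric, and every term in (\ref{eq:rho}) is
$(4n+4)$-Lipschitz in $x$. With (\ref{eq:compare}) this yields
$\rho(x,z)\le\rho(y,z)+M\rho(x,y)$. To check the triangle inequality we may
assume, by symmetry, that $\rho(x,y)=\theta\rho(y,z)$ with $0\le\theta\le1$.
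Then
\[
d(x,z)\le(1+M\theta)^{1/M}d(y,z)\le(1+\theta)\,d(y,z)
\le(1+\theta^{1/M})\,d(y,z)=d(y,z)+d(x,y).
\]
The statement about the topology follows from (\ref{eq:compare}).
\end{proof}

\subsection{The diameters of a compact set}\label{Sec:Graph}

Fix a compact set $K\subset\R^n$ with more than one point. Let $r>0$ be the
maximum of $\rho$ on $K\times K$, and let $u$ be the smallest scale with
$u\ge r/2$. By (\ref{eq:compare}),
\begin{equation}\label{eq:diam}
|x-y|\le3\ell r\le6\ell u\qquad\text{for all }x,y\in K .
\end{equation}
Let $\mathcal V$ be the finite set of tiles of the scales $u$, $2u$ and $4u$
that meet $K$.

\begin{lemma}\label{Lem:Graph}
There is a directed graph on $\mathcal V$ with the following properties.
\begin{compactenum}[\rm(i)]
\item Every arrow joins two remote tiles, and at most one arrow leaves each
tile.
\item If $x,y\in K$ and $\rho(x,y)=r$, then there are tiles $v\ni x$ and
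$w\ni y$ with $v\to w$ or $w\to v$.
\end{compactenum}
\end{lemma}

\begin{proof}
For $v\in\mathcal V$ put $m_v:=\max_K\varphi_v>0$. Then $a_{vw}m_vm_w\le r$ for
all remote $v,w\in\mathcal V$. Let $H$ be the graph on $\mathcal V$ whose edges
are the remote pairs for which equality holds.

Let $x,y\in K$ with $\rho(x,y)=r$, and let the supremum in (\ref{eq:rho}) be
attained by tiles $v,w$ of scale $s$. Then $x\in v$, $y\in w$, $r\le2s$ and
$\ell s\le|x-y|\le6\ell u$. So $v,w\in\mathcal V$, and $vw$ is an edge of $H$.

Put $b_v:=\frac12\ln r-\ln m_v$. Every edge of $H$ satisfies
$\ln a_{vw}=b_v+b_w$. The left-hand sides are linearly independent over $\Q$,
so any $k$ edges of $H$ have at least $k$ endpoints altogether. By Hall's
marriage theorem we can assign to each edge one of its endpoints, with no vertex
used twice. Direct each edge away from the assigned endpoint.
\end{proof}

\subsection{A random covering}\label{Sec:Cover}

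A \emph{cell} is a closed cube of the grid $\frac u{n+1}\Z^n$ that meets $K$. By
(\ref{eq:diam}) the number of cells is at most $(6\ell(n+1)+2)^n\le M^n$. A tile
$w$ is a \emph{target} of the cell $c$ if there is an arrow $v\to w$ such that
$v$ meets $c$. The tiles in $\mathcal V$ are open cubes with corners on the same
grid, so a tile in $\mathcal V$ that meets $c$ contains the interior of $c$.
Hence $c$ has at most $3(n+1)$ targets, and each target $w$ satisfies
\begin{equation}\label{eq:far}
\dist(c,w)\ge\ell u-\tfrac u{n+1}>4nu .
\end{equation}

A \emph{box} is a closed axis-parallel cube of side $4nu$ with corners in
$4u\Z^n$. Every cell is contained in exactly $n^n$ boxes, and every tile in
$\mathcal V$ meets at most $(n+1)^n<3n^n$ boxes. Put $k:=9(n+1)$. Then at most
$kn^n$ boxes meet a target of $c$, and by (\ref{eq:far}) none of them
contains $c$.

Select each box that meets $K$ independently with probability $p$, where
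$(1-p)^{n^n}=k/(k+1)$. Call a cell \emph{good} if it lies in a selected box and
no selected box meets any of its targets. These two conditions concern disjoint
sets of boxes. So each cell is good with probability at least
\[
\frac1{k+1}\Big(\frac k{k+1}\Big)^{k}\ \ge\ \frac1{\mathrm e\,(9n+10)} .
\]

Let $K'$ be the intersection of $K$ with the union of the good cells. Suppose
that $x,y\in K'$ and $\rho(x,y)=r$. By Lemma \ref{Lem:Graph}(ii) we may assume
that $x\in v$, $y\in w$ and $v\to w$. Then $w$ is a target of a good cell
containing $x$, so no selected box meets $w$. But $y\in w$ lies in a good cell
and hence in a selected box, a contradiction. As $K'$ is compact, it is empty or
has smaller $d$-diameter than $K$.

Repeat the experiment $q$ times independently. The expected number of cells that
are never good is at most $M^n\exp\big(-q/(\mathrm e\,(9n+10))\big)$. This is
less than $1$ if $q>\mathrm e\,(9n+10)\,n\ln M$, and then for some outcome the
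$q$ sets $K'$ cover $K$. For $n\ge2$ we have $9n+10\le14n$ and
$\ln M\le\ln(81n^2)\le8.34\ln n$, so that
$\mathrm e\,(9n+10)\,n\ln M<318\,n^2\ln n$. Thus
$q=\lfloor320\,n^2\ln n\rfloor$ suffices, and Theorem \ref{Th:Upper} is proved.

\section{Concluding remarks}

\subsection{The four-point scheme}\label{Sec:Four}

The direct approach to regular tetrahedra, discussed at the end of \cite{S02},
would be to rule out an $\Sym_4$-equivariant map from the non-constant
quadruples of points to the non-constant vectors of six edge lengths. A
classical argument shows that this cannot be done.

\begin{proposition}
For every $n\ge1$ there is an $\Sym_4$-equivariant map
\[
(\R^n)^4\setminus\{(x,x,x,x)\mid x\in\R^n\}\longrightarrow
\R^6\setminus\{(t,\dots,t)\mid t\in\R\}.
\]
\end{proposition}

\begin{proof}
Evaluating a quadratic form on the edges of a regular tetrahedron identifies the
quadratic forms on $\R^3$ with $\R^6$. So the target retracts equivariantly to
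the sphere $S^4$ of traceless forms of norm one, on which $\Sym_4$ acts through
$\mathrm O(3)/\{\pm1\}=\mathrm{SO}(3)$. This sphere has an
$\mathrm{SO}(3)$-equivariant self-map $\psi$ of degree $0$, due to Floyd (see
\cite{CM}).

The source retracts equivariantly to a sphere. Triangulate this sphere
invariantly, so that the quadruples with a repeated point form a subcomplex $Y$.
The action is free outside $Y$. On $Y$ the Euclidean distances define an
equivariant map to $S^4$. Suppose that an equivariant map to $S^4$ is given on
the union of $Y$ and the $j$-skeleton. After composition with $\psi$ it is
null-homotopic on the boundary of every $(j+1)$-simplex, so the composition
extends equivariantly over the $(j+1)$-skeleton. Induction on $j$ completes the
proof.
\end{proof}

\subsection{Higher dimensions and deformed spheres}\label{Sec:Open}

The splitting in Section \ref{Sec:Euler} uses that $\Z_5$ has exactly two orbits
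of edges. For a prime $p\ge7$ the non-constant $\Z_p$-invariant vectors of edge
lengths form a connected set, and the argument does not carry over. We do not
know whether $B(\R^n)$ tends to infinity. In dimension four, Corollary
\ref{Cor:Borsuk} and the Euclidean bound in the recent preprint \cite{ABPR} give
$5\le B(\R^4)\le7$.

The tetrahedra of \cite{BZ} exist for every metric on $S^2$, whereas Theorem
\ref{Th:Simplex} needs a three-dimensional ball. Whether every metric that
induces the usual topology on $S^2$ has four equidistant points is not decided
by our proof.

\end{document}
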